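\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\qedsymbol}{$\blacksquare$}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\Tr{\operatorname{Tr}}
\def\diag{\operatorname{diag}}
\def\R{\mathsf R}
\def\L{\mathsf L}
\def\cc{\mathsf c}
\def\sh{\mathsf s}
\def\A{\mathbf A}
\def\B{\mathbf B}
\def\eps{\varepsilon}
\def\fc{\mathfrak c}

\begin{document}

\title{Hypergeometric formulas for $L(f,4)$, Schoen's quintic, and a reciprocity law for Green's functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A reciprocity law is proved for automorphic Green's functions. It evaluates certain regulator integrals on modular curves whose singularities lie at CM points instead of cusps. We apply it to obtain exact hypergeometric formulas for the non-critical value $L(f,4)$ of six rigid Calabi--Yau threefolds, including Schoen's quintic.
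\end{abstract}

\section{Introduction}

This paper concerns hypergeometric formulas for non-critical $L$-values of modular forms. Our model is an evaluation which Rogers \cite{Ro} deduced from Bertin's work on three-variable Mahler measures:
\[
{_5F_4}\left(\substack{\frac54,\frac32,\frac74,1,1\\2,2,2,2};1\right)=\frac{256}{3}\log 2-\frac{5120\sqrt2}{3\pi^3}L(g,3).
\]
Here $g$ is the CM newform of weight $3$ and level $8$, which belongs to the quartic $x^4+y^4+z^4+1+4xyz=0$. Rogers posed the problem of finding all $L$-series with hypergeometric expressions.

One dimension higher we meet the polynomials
\[
\mathcal Q_t=1+x_1^5+x_2^5+x_3^5+x_4^5-5t\,x_1x_2x_3x_4,
\]
which Papanikolas, Rogers and Samart proposed for study in \cite{PRS}. Schoen \cite{Sc} showed that $\mathcal Q_1=0$ defines a rigid Calabi--Yau threefold, whose $L$-series is that of the non-CM newform $f=q+q^2+7q^3-7q^4+\cdots$ of weight $4$ and level $25$. We will prove that
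\begin{equation}\label{series}
\sum_{k=1}^\infty\left(\frac k5\right)\frac{5^k\,\Gamma(k/5)^5}{k!}=3750\sqrt5\,L(f,4),
\end{equation}
where $(\frac k5)$ is the Legendre symbol. The terms in each class modulo $5$ form a ${_5F_4}(1)$ series. With $\zeta=e^{2\pi i/5}$, an equivalent formula is
\begin{equation}\label{real}
\int_{(0,\infty)^4}\log\left|\frac{\mathcal Q_{\zeta^2}}{\mathcal Q_{\zeta}}\right|\frac{dx_1\,dx_2\,dx_3\,dx_4}{x_1x_2x_3x_4}=15\,L(f,4).
\end{equation}

The quintic is one of fourteen hypergeometric families of Calabi--Yau threefolds. Each has a period $\sum A(n)z^n$, where
\[
A(s)=\frac{(a)_s(1-a)_s(b)_s(1-b)_s}{\Gamma(1+s)^4},\qquad (a)_s=\frac{\Gamma(a+s)}{\Gamma(a)},
\]
and each has a newform of weight $4$ attached to its fibre at $z=1$ \cite{LTYZ}. Define
\begin{equation}\label{Rdef}
\begin{split}
\mathcal R(a,b)&=\frac1{2\pi i}\int_{\Re s=-1/10}A(s)\frac{\pi^3\cos\pi s}{\sin^3\pi s}\,\frac{ds}s\\
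&=-\frac{A'''(0)}6-\frac12\sum_{n=1}^\infty\left(\frac{A(s)}s\right)''\bigg|_{s=n}.
\end{split}
\end{equation}
For comparison, in the quintic case $-A'(0)-\sum A(n)/n$ is five times the Mahler measure of $\mathcal Q_1$. Our main result is that
\begin{equation}\label{main}
\mathcal R(a,b)=\frac{r}{\pi^2}\,L(f,4)
\end{equation}
in each of the following cases.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|l|c|c}
\text{mirror of}&(a,b)&\text{level}&\text{newform }f&r&\mathcal R(a,b)\approx\\\hline
X_5&(\frac15,\frac25)&25&q+q^2+7q^3+\cdots&9375/4&267.1\\
X_{3,3}&(\frac13,\frac13)&27&q-3q^2+q^4+\cdots&6561/4&131.8\\
X_{4,2}&(\frac14,\frac12)&16&q+4q^3-2q^5+\cdots&1536&161.5\\
X_{3,2,2}&(\frac13,\frac12)&36&q+18q^5+8q^7+\cdots&972&101.3\\
X_{4,3}&(\frac14,\frac13)&9&q-8q^4+20q^7+\cdots&8019/4&198.2\\
X_{4,4}&(\frac14,\frac14)&32&q-8q^3-10q^5+\cdots&3072&275.8
\end{array}
\]
Only the form of level $9$ has complex multiplication. Integrals such as \eqref{Rdef} arise as regulator periods of the Milnor symbol of the toric coordinates \cite{DK,GK}, so Eq.~\eqref{main} is an identity of the kind predicted by Beilinson's conjectures. The proofs do not use this interpretation.

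To our knowledge, the only earlier proved formula of this kind for any of the fourteen families is the Mahler measure formula of \cite{PRS}, for $(a,b)=(\frac12,\frac12)$ and level $8$. That case and ours are the seven of lowest level. They include the mirrors of all five Calabi--Yau complete intersections in projective space. The \emph{critical} values and periods were studied in \cite{Zu,BKSZ}, and B\"onisch, Golyshev and Klemm \cite{BGK} proved period identities by fibering the threefolds in modular $K3$ surfaces. Golyshev and Kerr \cite{GK} have tested Beilinson's conjectures numerically for hypergeometric motives of rank four.

We use the same fibering method, but it does not suffice for $L(f,4)$. It turns $\mathcal R(a,b)$ into the regulator of the product of an Eisenstein class and a modular function. The known evaluations of such regulators \cite{Be,DS,RZ,BN} require the function to be a modular unit, and ours has its zeros and poles at CM points. Section \ref{recip} removes this obstacle with a reciprocity law that trades the CM points for cusps. Section \ref{periods} converts the resulting Petersson products into periods. We treat the quintic in Section \ref{quintic} and the other five cases in Section \ref{others}.

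\section{A reciprocity law for Green's functions}\label{recip}

Let $z,\tau$ lie in the upper half-plane $\mathbb H$, and put $y=\Im z$, $v=\Im\tau$, $q=e^{2\pi i\tau}$. Write $d\mu$ for hyperbolic area, $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. If $g\in GL_2^+(\mathbb R)$ has bottom row $(c,d)$, put $J_g=(c\tau+d)/|c\tau+d|$. On functions of weight $k$ define
\[
\phi|g=J_g^{-k}\,\phi\circ g,\qquad \R=2iv\partial_\tau+\tfrac k2,\qquad \L=-2iv\partial_{\bar\tau}-\tfrac k2 .
\]
Holomorphic forms $f$ are slashed through $v^{k/2}f$. The operators $\R$ and $\L$ raise and lower the weight by $2$, obey Leibniz's rule, and commute with slashing. In weights $2$ and $-2$ respectively,
\begin{equation}\label{stokes}
(\L\phi)\,d\mu=-d(\phi\,d\tau/v),\qquad(\R\phi)\,d\mu=-d(\phi\,d\bar\tau/v).
\end{equation}

Let $f$ be a cusp form of weight $4$ on a group $\Gamma$. If $\phi$ transforms like $v^2f$, put $(\phi,f)=\int_{\Gamma\backslash\mathbb H}\phi\,v^2\bar f\,d\mu$, and let $\|f\|^2=(v^2f,f)$. Since $\R(v^2\bar f)=0$, Stokes' theorem gives
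\begin{equation}\label{ortho}
(\R\phi,f)=0
\end{equation}
for $\phi$ of weight $2$ which is smooth off a discrete set, locally bounded, and of polynomial growth, provided the integral converges.

We need an explicit case of the resolvent kernel \cite{Fa}. Put
\[
\cc=\frac{z-\bar\tau}{2i\sqrt{yv}},\qquad \sh=\frac{z-\tau}{2i\sqrt{yv}},\qquad k(z,\tau)=-\cc\log\left|\frac{\sh}{\cc}\right|^2-\frac1{\bar\cc}.
\]
These are invariant under simultaneous slashing in $(z,\tau)$, with weights $(-1,1)$ for $\cc$ and $k$, and $(-1,-1)$ for $\sh$. We have $|\cc|^2-|\sh|^2=1$ and
\[
\R_z\cc=\bar\sh,\qquad\R_z\sh=\bar\cc,\qquad\R_\tau\sh=-\cc,\qquad\R_\tau\bar\cc=-\bar\sh .
\]
The other $\R$-derivatives of $\cc,\sh,\bar\cc,\bar\sh$ vanish, and the $\L$-derivatives follow by conjugation. Hence
\begin{gather}
\R_\tau k=\frac1{\sh\,\bar\cc^{\,2}},\qquad \R_zk=-\bar\sh\log\left|\frac\sh\cc\right|^2-\frac1\sh,\label{k1}\\
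\L_z\R_zk=k,\quad\L_\tau\R_\tau k=0,\quad\L_\tau\R_zk=-\bar k,\quad\L_z\R_\tau k=-2\bar\cc^{\,-3}.\label{k2}
\end{gather}
All of these are $O(|\cc|^{-3})$ as $|\cc|\to\infty$. For $y>v$ we also have
\begin{equation}\label{const}
\int_{-\infty}^\infty k(z+t,\tau)\,dt=2\pi v^{3/2}y^{-1/2}.
\end{equation}
Indeed, $\L_z\R_zk=k$ makes the integral a combination of $y^{3/2}$ and $y^{-1/2}$, and the coefficients follow from $k\sim1/(2\cc\bar\cc^{\,2})$.

Now fix the following data.
\begin{itemize}
\item A subgroup $\Gamma\ni-1$ of finite index in $SL_2(\mathbb Z)$, and a double coset $M=\Gamma W\Gamma$, where $W$ is an integer matrix of positive non-square determinant.
\item A unitary representation $\rho$ of $\Gamma$ with $\rho(-1)=-1$, an even unitary character $\nu$, and a map $\sigma$ from $M$ to unitary matrices such that
\begin{equation}\label{sigma}
\sigma(\delta g\gamma)=\nu(\gamma)^{-1}\rho(\gamma)^{-1}\sigma(g)\rho(\delta)^{-1}\qquad(\delta,\gamma\in\Gamma).
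\end{equation}
\item A real combination $\eps$ of the weight $0$ Eisenstein series of $\Gamma$ at $s=2$. We put $\eps_2=\frac12\R\eps$, so that $\L\eps_2=\eps$.
\end{itemize}
For each cusp $\fc=g_\fc\infty$, with $g_\fc\in SL_2(\mathbb R)$, let $\pm g_\fc T^{h_\fc}g_\fc^{-1}$ generate the stabilizer $\Gamma_\fc$. Let $\Pi_\fc$ be the orthogonal projection onto the vectors fixed by $\rho(g_\fc T^{h_\fc}g_\fc^{-1})$, and write $\eps|g_\fc=e_\fc v^2+O(1/v)$. Define Eisenstein series of weight $1$ by
\[
\mathbf a_\fc=\sum_{\gamma\in\Gamma_\fc\backslash\Gamma}(v^{3/2}|g_\fc^{-1}\gamma)\,\Pi_\fc\rho(\gamma),\qquad
\mathbf b_\fc=\sum_{g\in\Gamma_\fc\backslash M}(v^{3/2}|g_\fc^{-1}g)\,\sigma(g)\Pi_\fc .
\]
Finally put $\kappa_g(\tau)=J_g(\tau)^{-1}k(\tau,g\tau)$, and for $\gamma\in M$ let
\[
U_\gamma=\frac12\sum_{g\in\Gamma\gamma}\Tr\sigma(g)\,\kappa_g,\qquad V_\gamma=\frac12\sum_{g\in\Gamma\gamma}\Tr\sigma(g)\,\bar\kappa_g .
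\]
For $\delta\in\Gamma$ we have $U_\gamma(\delta\tau)=\nu(\delta)U_{\gamma\delta}(\tau)$, and likewise for $V_\gamma$. These functions are singular only at fixed points of elements of $M$, which are CM points.

\begin{theorem}\label{thm:recip}
Suppose that $S_3(\Gamma,\rho)=S_3(\Gamma,\bar\rho)=0$. Then for every $f\in S_4(\Gamma,\nu)$,
\begin{equation}\label{law}
\begin{split}
\Big(\sum_{\gamma\in\Gamma\backslash M}\big(\eps_2\,\R U_\gamma-(\eps_2|\gamma)\,\R V_\gamma\big),\,f\Big)
&=-3\pi\sum_\fc\frac{e_\fc}{h_\fc}\big(\Tr(\R\mathbf a_\fc\cdot\mathbf b_\fc),f\big)\\
&=3\pi\sum_\fc\frac{e_\fc}{h_\fc}\big(\Tr(\mathbf a_\fc\cdot\R\mathbf b_\fc),f\big).
\end{split}
\end{equation}
\end{theorem}

The argument is modelled on Weil reciprocity and on the calculus of Green's functions in \cite{Go}. The absence of cusp forms plays the same role as it does for the higher Green's functions of \cite{GZ}.

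\begin{proof}
Slashing in the variable $\tau$, form the absolutely convergent series
\[
\A(z,\tau)=\frac12\sum_{\gamma\in\Gamma}(k|\gamma)\rho(\gamma),\qquad\B(z,\tau)=\frac12\sum_{g\in M}(k|g)\sigma(g).
\]
Slashing by $\delta\in\Gamma$ in $z$ turns them into $\rho(\delta)\A$ and $\B\rho(\delta)^{-1}$. Slashing in $\tau$ turns them into $\A\rho(\delta)^{-1}$ and $\nu(\delta)\rho(\delta)\B$. The hypothesis gives
\begin{equation}\label{bergman}
\sum_{\gamma\in\Gamma}(\bar\cc^{\,-3}|\gamma)\rho(\gamma)^{\pm1}=0,
\end{equation}
because these sums are $v^{3/2}$ times cuspidal Poincar\'e series of weight $3$. Write a prime for $\R_\tau$ and a dot for $\R_z$. By \eqref{k2} and \eqref{bergman}, away from the singularities,
\[
\L_z\dot\A=\A,\qquad\L_z\dot\B=\B,\qquad\L_z\A'=\L_z\B'=0 .
\]
Define
\begin{gather*}
X_+=\eps_2(z)\Tr(\A'\dot\B-\dot\A\B'),\qquad X_-=\eps(z)\Tr(\A'\B-\A\B'),\\
X_0=\eps(z)\Tr(\A\dot\B-\dot\A\B).
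\end{gather*}
These are $\Gamma$-invariant in $z$, of weights $2,-2,0$. Leibniz's rule gives
\begin{align*}
\L_zX_+&=\eps\Tr(\A'\dot\B-\dot\A\B')+\eps_2\Tr(\A'\B-\A\B'),\\
\R_zX_-&=\eps\Tr(\dot\A'\B+\A'\dot\B-\dot\A\B'-\A\dot\B')+2\eps_2\Tr(\A'\B-\A\B'),
\end{align*}
and therefore
\begin{equation}\label{key}
\L_zX_+-\tfrac12\R_zX_-=\tfrac12\R_\tau X_0 .
\end{equation}

Take $\tau$ outside a discrete set, so that $\tau$ and the points $\gamma\tau$, $\gamma\in\Gamma\backslash M$, are inequivalent and not elliptic. Integrate \eqref{key} over $z\in\Gamma\backslash\mathbb H$, omitting small discs about these points and neighbourhoods of the cusps. By \eqref{stokes}, the left side becomes the boundary integral of $-(X_+dz-\frac12X_-d\bar z)/y$.

Near $z=\tau$, Eq.~\eqref{k1} shows that the polar part of $X_+$ is $\eps_2\Tr(\dot\B+\B')/\sh$. The term with $d\bar z$ contributes nothing in the limit. Since $\Tr\B(\tau,\tau)=\sum U_\gamma$, this disc contributes $-4\pi\eps_2\sum\R U_\gamma$.

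Near $z=\gamma\tau$ it is $\B$ that is singular. Since $\kappa_{g^{-1}}=\bar\kappa_g$, we have $J_\gamma\Tr(\A(\gamma\tau,\tau)\sigma(\gamma))=V_\gamma$. The same calculation now gives $4\pi(\eps_2|\gamma)\R V_\gamma$.

In the coordinate of a cusp $\fc$, Eq.~\eqref{const} shows that the constant terms of $\A$ and $\B$ in $z$ are $(2\pi/h_\fc)y^{-1/2}\mathbf a_\fc$ and $(2\pi/h_\fc)y^{-1/2}\mathbf b_\fc$. The operator $\R_z$ multiplies these by $-1$. The other Fourier terms are exponentially decaying Whittaker functions. Thus the cusp contributes $-6\pi^2(e_\fc/h_\fc)\Tr(\mathbf a_\fc'\mathbf b_\fc-\mathbf a_\fc\mathbf b_\fc')$.

The constant terms cancel in $X_0$, so $Y(\tau)=\int X_0\,d\mu(z)$ converges. We may move $\R_\tau$ outside the principal value integral, because the motion of a disc with centre $p$ produces only a multiple of $\oint d\bar z/(z-p)=0$ and terms tending to zero. We obtain
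\begin{equation}\label{pointwise}
-4\pi\sum_\gamma\big(\eps_2\R U_\gamma-(\eps_2|\gamma)\R V_\gamma\big)-6\pi^2\sum_\fc\frac{e_\fc}{h_\fc}\Tr(\mathbf a_\fc'\mathbf b_\fc-\mathbf a_\fc\mathbf b_\fc')=\tfrac12\R Y .
\end{equation}

The singularities of $X_0$ are at worst a logarithm times a simple pole. They are uniformly integrable, so $Y$ is locally bounded. Suppose next that $\tau$ has large height $H$ in a cusp, and let $C$ be a large constant. Where $z$ has height at most $CH$, the bound $O(|\cc|^{-3})$ shows that the series are polynomially bounded in $H$, apart from these singularities. Above that height the Fourier expansions apply and $X_0$ decays exponentially. So $Y$ has polynomial growth.

Now pair \eqref{pointwise} with $f$, and apply \eqref{ortho} to $Y$ and to $\Tr(\mathbf a_\fc\mathbf b_\fc)$.
\end{proof}

The next lemma will let us identify the left side of \eqref{law}. Let $\Delta=\L\R$ be the hyperbolic Laplacian.

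\begin{lemma}\label{UV}
Under the same hypothesis, $U_\gamma+V_\gamma$ is harmonic and $\Delta(U_\gamma-V_\gamma)=2(U_\gamma-V_\gamma)$, away from the singularities. Both functions are $O(v)$ at each cusp. If $g$ fixes $\tau_*$, then
\[
\kappa_g=-J_g(\tau_*)^{-1}\log|\tau-\tau_*|^2+O(1),\qquad 2\Re J_g(\tau_*)=\Tr g/\sqrt{\det g}.
\]
\end{lemma}
\begin{proof}
Adding the four equations \eqref{k2} gives $\Delta\kappa_g=\kappa_g-\bar\kappa_g-2(\bar\cc^{\,-3}|g)(\tau,\tau)$. By \eqref{bergman}, the last term and its conjugate disappear on summation. In the coordinate of a cusp, the upper triangular $g$ contribute $O(\sum_n(1+|n|/v)^{-3})=O(v)$, and the others contribute $O(1)$. The last assertion follows from the definition of $k$.
\end{proof}

\section{From Petersson products to periods}\label{periods}

From now on $N\in\{2,3\}$ and $W=\left(\begin{smallmatrix}0&-1\\N&0\end{smallmatrix}\right)$. The matrices $T$ and $W/\sqrt N$ generate the triangle group $\Gamma_0(N)^+$. Its elliptic points are $\tau_0=i/\sqrt N$, of order $2$, and the fixed point $\tau_1$ of $TW$, of order $2N$. Let $\operatorname{sgn}$ be its character with kernel $\Gamma_0(N)$. Put
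\[
u=N^{6/(N-1)}\left(\frac{\eta(N\tau)}{\eta(\tau)}\right)^{24/(N-1)},\quad x=\frac{4u}{(1+u)^2},\quad E=\frac{N^2E_4(N\tau)-E_4(\tau)}{N^2-1}.
\]
Then $u$ and $x$ are Hauptmoduln for $\Gamma_0(N)$ and $\Gamma_0(N)^+$, with $u\circ W=1/u$, $u(\tau_0)=1$ and $u(\tau_1)=-1$. Set $a_N=\frac14,\frac13$ for $N=2,3$. Ramanujan's theories of signatures $4$ and $3$ give
\begin{equation}\label{theta}
\theta:={_3F_2}\left(\substack{a_N,\frac12,1-a_N\\1,1};x\right)=\frac{NE_2(N\tau)-E_2(\tau)}{N-1},\qquad\theta\,\frac{dx}x=2\pi iE\,d\tau .
\end{equation}
The second identity is the derivative of Rogers's $q$-expansions for his Mahler measures $f_4$ and $f_3$ \cite{Ro}. The form $\theta$ has weight $2$, and $\theta|W=-\theta$. The solutions of its hypergeometric equation are $P(\tau)\theta$, for polynomials $P$ of degree at most $2$.

Let $\eps^\circ=\sum\Im(\gamma\tau)^2$ be the Eisenstein series of $SL_2(\mathbb Z)$, and from now on let
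\[
\eps(\tau)=\big(\eps^\circ(N\tau)-\eps^\circ(\tau)\big)/(N^2-1).
\]
Then $\eps\sim v^2$, $\eps|W=-\eps$ and $\R\eps_2=3v^2E$. If $P(X,X')$ denotes the polarization of $P(X)$, put
\[
\Phi_P=\frac{\eps_2P(\tau)+\eps P(\tau,\bar\tau)+\bar\eps_2P(\bar\tau)}{3v}.
\]
The operator $\R$ sends $P(\tau)/v$, $P(\tau,\bar\tau)/v$, $P(\bar\tau)/v$ to $-2P(\tau,\bar\tau)/v$, $-P(\bar\tau)/v$, $0$. Hence $\R\Phi_P=vEP(\tau)$, and for real $P$,
\begin{equation}\label{dPhi}
d\Phi_P=\Im\big(E(\tau)P(\tau)\,d\tau\big).
\end{equation}
For $g\in\Gamma_0(N)^+$ we have $\Phi_P\circ g=\operatorname{sgn}(g)\Phi_{P|g}$, where $P|g=(cX+d)^2P(gX)$. Since $-1$ is not an eigenvalue of $TW$ on polynomials, every $\Phi_P$ vanishes on the orbit of $\tau_1$.

We will use the Eichler--Shimura isomorphism \cite[Ch.~8]{Sh}. For $\rho$ of finite image and $\mathcal V=\operatorname{Sym}^{k-2}\otimes\rho$, it identifies $H^1_{\rm par}(G,\mathcal V)$ with $S_k(G,\rho)\oplus\overline{S_k(G,\bar\rho)}$. If $G$ has genus zero and $k>2$, then
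\begin{equation}\label{dim}
\dim H^1_{\rm par}(G,\mathcal V)=\sum_p\operatorname{codim}\mathcal V^{G_p}-2\dim\mathcal V,
\end{equation}
where $p$ runs over the cusps and elliptic points.

\begin{lemma}\label{closed}
Let $G$ have finite index in $\Gamma_0(N)^+$. Let $\ell$ transform under $G$ by a character $\nu$ of finite order, decay exponentially at the cusps, and be harmonic except for logarithmic singularities in the orbit of $\tau_1$. Put
\[
\omega_P=\Phi_P(\partial-\bar\partial)\ell-\ell(\partial-\bar\partial)\Phi_P .
\]
Define $H\in S_4(G,\nu\operatorname{sgn})$ by $(v^2H,f)=(\eps_2\R\ell,f)$ for all $f$, and define $H^*$ in the same way from $\bar\ell$. Then
\[
3i\,\omega_P=HP(\tau)\,d\tau+\overline{H^*}P(\bar\tau)\,d\bar\tau+d\phi_P,
\]
where $\phi_P$ is continuous, is linear in $P$, has limits at the cusps, and satisfies $\phi_P\circ g=\nu(g)\operatorname{sgn}(g)\phi_{P|g}$.
\end{lemma}
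\begin{proof}
The form $\omega_P$ is closed because $\ell$ and $\Phi_P$ are harmonic. Its singularities are only logarithmic, since $\Phi_P$ vanishes there, so it has a continuous primitive on $\mathbb H$. It decays at the cusps, so the primitive defines a parabolic cocycle. The Eichler--Shimura isomorphism gives the decomposition with some $H$ and $H^*$.

To find $H$, wedge with $\bar f\,d\bar\tau$, substitute $P=(X-\bar\tau)^2$, and integrate over $G\backslash\mathbb H$. Exact forms contribute nothing, so we may replace $\omega_P$ by $\omega_P+d(\ell\Phi_P)$, whose $(1,0)$ part is $2\Phi_P\partial\ell$. For this $P$ we have $6i\Phi_P\partial\ell=-4\eps_2\R\ell\,d\tau$ and $HP(\tau)=-4v^2H$. This identifies $H$, and conjugation identifies $H^*$.
\end{proof}

\section{The formula for the quintic}\label{quintic}

In this section $N=2$, $f=\sum a_nq^n$ is Schoen's newform, and $\mathcal S$ is the series in \eqref{series}.

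Let $\mathcal N\subset GL_2(\mathbb F_5)$ be the normalizer of the quaternion group generated by $S$ and $\diag(2,3)$. It has order $96$ and contains the diagonal matrices. Its image in $PGL_2(\mathbb F_5)\cong\mathfrak S_5$ is a point stabilizer $\mathfrak S_4$. Let $\Gamma$ and $M$ consist of the integer matrices of determinant $1$ and $2$ that reduce into $\mathcal N$. Then $M=\Gamma W\Gamma$. Put $\Gamma'=\Gamma\cap\Gamma_0(2)$, and let $G$ be generated by $\Gamma'$ and $W/\sqrt2$.

The group $\Gamma$ has genus zero, one cusp of width $5$, and elliptic points of orders $2,3,3$. So $S_4(\Gamma)$ has dimension one. Klein's resolvent $j=t^3(t^2+5t+40)$ gives a Hauptmodul $t=q^{-1/5}-1-6q^{1/5}+\cdots$, and $S_4(\Gamma)$ is spanned by
\[
E_4/t=q^{1/5}+q^{2/5}+7q^{3/5}+\cdots.
\]
Since $\mathcal N$ contains the diagonal matrices, replacing $\tau$ by $5\tau$ gives a Hecke eigenform on $\Gamma_0(25)$. It is not old, as the newform of level $5$ has $a_2=-4$. So it is $f$. Put $f_j(\tau)=f((\tau+j)/5)$ for $j$ modulo $5$. Then $\sum f_j=0$, because $S_4(SL_2(\mathbb Z))=0$.

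The group $G$ has index $5$ in $\Gamma_0(2)^+$. The elements $T$, $TW$, $W$ act on its cosets as a $5$-cycle, a $4$-cycle and a transposition. Hence $G$ has elliptic points of orders $2,2,2,4$, and a Hauptmodul $h=q^{-1/5}+O(1)$ with
\[
h^4(h+5)=256/x .
\]
(Both $t$ and $h$ have real coefficients, since $\diag(-1,1)\in\mathcal N$.) This is the covering used in \cite{BGK}. For $\mathcal V=\operatorname{Sym}^2\otimes\operatorname{sgn}$, Eq.~\eqref{dim} gives $2+1+1+1+3-6=2$. Therefore $S_4(G,\operatorname{sgn})$ is spanned by
\[
F=f_0-f_0|W=f_0(\tau)-4f_0(2\tau).
\]

\begin{lemma}\label{symbols}
Let $m_n(j)=\int_0^{i\infty}f_j(\tau)\tau^nd\tau$, and write $m_1(1)=\alpha+i\beta$ with $\alpha,\beta$ real. Then $m_n(-j)=(-1)^{n+1}\overline{m_n(j)}$ and
\[
\begin{array}{c|ccc}
&j=0&j=1&j=2\\\hline
m_0&-2i\beta&-3\alpha+i\beta&-4\alpha\\
m_1&-4\alpha&\alpha+i\beta&\alpha+i\beta\\
m_2&2i\beta&4\alpha&3\alpha-i\beta
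\end{array}
\]
Moreover $\|f_0\|^2=-\frac52\alpha\beta$ on $\Gamma$.
\end{lemma}
\begin{proof}
The first relation holds because the $a_n$ are real. Both $S$ and $TST^{-2}$ lie in $\Gamma$, so $f_j|S=f_{j^*}$, where $j\mapsto j^*$ is the permutation $(12)(34)$. Substituting $\tau\mapsto-1/\tau$, and splitting the path at the cusp $1$, we get
\[
m_n(j^*)=(-1)^{n+1}m_{2-n}(j),\qquad m_0(j)=m_0(j+1)-(m_2-2m_1+m_0)(j^*-1).
\]
Together with $\sum_jm_n(j)=0$, these linear equations have exactly the solutions in the table.

Haberland's formula \cite{Co}, which is Stokes' theorem on the triangle with vertices $0,1,\infty$, reads
\[
24\|f_0\|^2=-\Im\sum_j\int_0^{i\infty}\!\!\int_0^{i\infty}f_{j+1}(z)\overline{f_j(\tau)}(z+1-\bar\tau)^2dz\,d\bar\tau .
\]
By the table, the terms with $1,\bar\tau,\bar\tau^2$ contribute $18\alpha\beta$, $24\alpha\beta$, $18\alpha\beta$ to the imaginary part.
\end{proof}

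The function $1+5/h$ is not a modular unit. The reciprocity law nevertheless evaluates its regulator.

\begin{lemma}\label{proj}
If $\ell=\log|1+5/h|$, then in Lemma \ref{closed} we have
\[
H=H^*=-\frac{72}\alpha\left(\frac5{4\pi}\right)^4L(f,4)\,F .
\]
\end{lemma}
\begin{proof}
Let $\psi$ be the character modulo $5$ with $\psi(2)=i$. As $5\nmid96$, the standard representation of $\mathcal N$ lifts to a unitary representation $\rho$ with $\rho(\diag(d',d))=\diag(\psi(d'),\psi(d))$. On $\Gamma$ it takes values in $SU(2)$. For $\mathcal V=\operatorname{Sym}^1\otimes\rho$, Eq.~\eqref{dim} gives $2+2+2+2-8=0$. So Theorem \ref{thm:recip} applies, with $\sigma=\rho^{-1}$, $\nu=1$, the cusp form $f_0$, and the Eisenstein series $\eps^\circ$.

\emph{The left side of \eqref{law}.} An elliptic element $g\in\Gamma W$ has trace $0$, $\pm1$ or $\pm2$. Trace $\pm1$ would give an element of order $6$ in $\mathfrak S_4$, so it does not occur. If the trace is $0$, then $\Tr\sigma(g)=0$. If the trace is $2$, the eigenvalues modulo $5$ are $3$ and $4$, so $\Tr\sigma(g)=i-1$. In that case $g\in\Gamma'W$, because its first column and its trace are even.

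Thus $U_W$ and $V_W$ are singular only at the points of order $4$ for $G$. These are the zeros of $h+5$, which have order $4$ in $\tau$. Each is fixed by two matrices $g$ and $2g^{-1}$ of trace $2$. By Lemma \ref{UV}, both functions equal $e^{-\pi i/4}\log|h+5|+O(1)$ there.

It follows that $U_W-V_W$ is a smooth solution of $\Delta\phi=2\phi$ on $\Gamma'\backslash\mathbb H$. Being $O(v)$, it has no $v^2$ term and so decays at the cusps. It vanishes by the maximum principle. Next, $U_W-e^{-\pi i/4}\log|h+5|$ is harmonic and $O(v)$. Since $\Gamma'$ has two cusps, it is a combination of $1$ and $\log|u|$. Using $5\log|h+5|=4\ell+\log|256/x|$, we find
\[
U_W=V_W=\tfrac45e^{-\pi i/4}\ell+(\text{a function invariant under }\Gamma_0(2)).
\]
Unfold the left side of \eqref{law} to $\Gamma'\backslash\mathbb H$. The invariant function contributes nothing, because $\sum f_j=0$. Since $\eps^\circ-\eps^\circ|W=-3\eps$, the result is
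\begin{equation}\label{left}
-\tfrac{12}5e^{-\pi i/4}(\eps_2\R\ell,f_0)_{\Gamma'} .
\end{equation}

\emph{The right side of \eqref{law}.} Modulo $\Gamma_\infty$, the upper triangular elements of $M$ are $\diag(2,1)$, $\diag(1,2)$ and $\left(\begin{smallmatrix}1&5\\0&2\end{smallmatrix}\right)$. Hence
\[
\mathbf b=\sum_{\delta\in\Gamma_\infty\backslash\Gamma}(v^{3/2}|\delta)\rho(\delta)^{-1}\Lambda,\qquad\Lambda=2^{-1/2}\diag(1-4i,\,4-i).
\]
Write $\R\mathbf a=2v^{3/2}\sum_\gamma(c\tau+d)^{-3}\rho(\gamma)=2v^{3/2}\sum_n\mathbf e_nq^{n/5}$. Unfolding $\mathbf b$ gives
\begin{equation}\label{RS}
(\Tr(\R\mathbf a\cdot\mathbf b),f_0)=60\left(\frac5{4\pi}\right)^4\sum_n\frac{a_n\Tr(\mathbf e_n\Lambda)}{n^s}\bigg|_{s=4}.
\end{equation}
Here and in Section \ref{others} the unfolded integral converges absolutely, and the Dirichlet series is evaluated by analytic continuation.

Every coprime pair $(c,d)$ is the bottom row of an element of $\Gamma$. The matrices $\gamma_1=TST^{-2}$ and $\diag(2,3)\gamma_1$ have orders $3$ and $6$ modulo $5$. So their traces under $\rho$ are $-1$ and $1$, which gives $\rho_{22}(\gamma_1)=(i-1)/2$. Multiplying by diagonal matrices on both sides, we obtain
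\[
\rho_{22}(\gamma)=\overline{\rho_{11}(\gamma)}=\begin{cases}\psi(d),&5\mid c,\\-\frac{1+i}2\,\psi(d),&5\nmid c.\end{cases}
\]
Let $\mathfrak g$ be the Gauss sum of $\psi$. The functional equation gives
\begin{equation}\label{gauss}
\frac{4\pi^3i\,\mathfrak g}{125L(\psi,3)}=\frac2{L(\bar\psi,-2)}=-(2+i).
\end{equation}
For $5\nmid n$, Lipschitz's formula therefore yields
\[
(\mathbf e_n)_{22}=\overline{(\mathbf e_n)_{11}}=\frac{1+3i}2\sum_{d\mid n}\bar\psi(d)d^2 .
\]
The other $n$ have $a_n=0$. By Lemma \ref{symbols},
\[
\mathfrak g\,L(f\otimes\bar\psi,2)=-\frac{4\pi^2}{25}\sum_j\psi(j)m_1(j)=-\frac{8\pi^2}{25}i(1+i)\beta .
\]
Rankin's factorization and the conjugate of \eqref{gauss} now give
\[
\sum_n\frac{a_n(\mathbf e_n)_{22}}{n^s}\bigg|_{s=4}=\frac{1+3i}2\,\frac{L(f,4)L(f\otimes\bar\psi,2)}{L(\bar\psi,3)}=-\frac{10i\beta}\pi L(f,4).
\]
So the Dirichlet series in \eqref{RS} equals $30e^{-\pi i/4}\beta L(f,4)/\pi$. Multiplying \eqref{RS} by $-3\pi/5$ and comparing with \eqref{left}, we find
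\[
(\eps_2\R\ell,f_0)_{\Gamma'}=450\left(\frac5{4\pi}\right)^4\beta L(f,4).
\]
Finally $(v^2F,f_0)_{\Gamma'}=(3-\frac{a_2}2)\|f_0\|^2=-\frac{25}4\alpha\beta$. Both $\eps_2\R\ell$ and $F$ change sign under $W$, so $H/F$ is the quotient of these two numbers.
\end{proof}

\begin{theorem}\label{thm:quintic}
We have $\mathcal S=3750\sqrt5\,L(f,4)$.
\end{theorem}
\begin{proof}
Let $Q=2X^2+1$. For $j=\pm1$, integrate the identity of Lemma \ref{closed} from $\tau_0+j$ to $j+i\infty$ with $P=Q(X-j)$, and subtract the two results. The element $T^jWT^{-j}/\sqrt2$ lies in $G$ and fixes both $\tau_0+j$ and $P$, so $\phi_P(\tau_0+j)=0$. The values $\phi_P(i\infty)$ cancel, since by $T^5$-invariance they depend only on the leading coefficient of $P$. The remaining integrals are odd in $j$. Thus
\begin{equation}\label{thimble}
3i\int_{\tau_0+1}^{1+i\infty}\omega_{Q(X-1)}=2\Re\int_{\tau_0}^{i\infty}H(\tau+1)Q(\tau)\,d\tau .
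\end{equation}
The form $F(\tau+1)=f_1(\tau)-4f_2(2\tau)$ changes sign under $W$, so
\[
2\Re\int_{\tau_0}^{i\infty}F(\tau+1)Q\,d\tau=\Re\big[2m_2(1)+m_0(1)-m_2(2)-2m_0(2)\big]=10\alpha .
\]
By Lemma \ref{proj}, the right side of \eqref{thimble} is $-720(5/4\pi)^4L(f,4)$.

Put $Z=1+5/h$. On the imaginary axis $EQ\,d\tau$ is purely imaginary, so on our path $\omega=i\Phi_Q(iv)\,d\arg Z(1+iv)$. Also $\Phi_Q(\tau_0)=0$. Integrating by parts and using \eqref{dPhi}, the left side of \eqref{thimble} becomes
\begin{equation}\label{argint}
-3\int_{1/\sqrt2}^\infty\arg Z(1+iv)\,(2v^2-1)E(iv)\,dv .
\end{equation}
On this path $Z-1=5\zeta(x/256)^{1/5}Z^{1/5}$, with $0<x\le1$. Lagrange inversion gives the uniformly convergent series
\[
\log Z=\sum_{k\ge1}\frac{\Gamma(k/5)\Gamma(4k/5)\sin(4\pi k/5)}{\pi\,k!}(5\zeta)^k\left(\frac x{256}\right)^{k/5}.
\]

We claim that for $s>0$,
\begin{equation}\label{mellin}
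8\pi^3\int_{1/\sqrt2}^\infty\left(\frac x{256}\right)^s(2v^2-1)E(iv)\,dv=\frac{\Gamma(s)^4}{\Gamma(4s)} .
\end{equation}
Dirichlet's integral over the simplex $t_1+\dots+t_4=1$, with $x=256t_1t_2t_3t_4$, writes the right side as $\int_0^1(x/256)^sD(x)\,dx/x$. The density $D$ solves the hypergeometric equation of $\theta$. Near $x=1$, which is a nondegenerate maximum, it is $\sqrt{1-x}$ times an analytic function. So $D$ changes sign under $W$, and is a multiple of $Q(\tau)\theta$. The triple pole at $s=0$ gives $D\sim2\log^2x$ as $x\to0$. Hence $D=4\pi^2(2v^2-1)\theta$, and \eqref{theta} proves the claim.

Since $\sin\frac{2\pi k}5\sin\frac{4\pi k}5=\frac{\sqrt5}4(\frac k5)$, termwise integration shows that \eqref{argint} equals $-3\sqrt5\,\mathcal S/(32\pi^4)$. Comparing the two sides of \eqref{thimble} gives $\sqrt5\,\mathcal S=18750L(f,4)$.
\end{proof}

\begin{corollary}
Eq.~\eqref{real} is true, and $\mathcal R(\frac15,\frac25)=\frac{9375}{4\pi^2}L(f,4)$.
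\end{corollary}
\begin{proof}
Let $w=5x_1x_2x_3x_4/(1+\sum x_i^5)$, which lies in $(0,1]$. The logarithm in \eqref{real} is $\frac{\sqrt5}2\sum(\frac k5)w^k/k$, and the integral of $w^k$ is $5^{k-4}\Gamma(k/5)^5/\Gamma(k)$. So the left side of \eqref{real} is $\sqrt5\,\mathcal S/1250$.

Next, $A(s)=5^{-5s}\Gamma(1+5s)/\Gamma(1+s)^5$. Move the contour in \eqref{Rdef} to the left. The residue at $s=-k/5$ is $\sqrt5/(8\pi^2)$ times the $k$th term of $\mathcal S$, and the integrand is $O(|s|^{-3})$ on the lines $\Re s=-n-\frac1{10}$.
\end{proof}

\section{Five more formulas for $L(f,4)$}\label{others}

The remaining rows of the table have $a=a_N$ and $b=1/m$, where $(N,m)$ equals $(3,3)$, $(2,2)$, $(3,2)$, $(2,3)$ and $(2,4)$ respectively. Let $\chi$ be the character modulo $Nm$ induced by $\chi_{-3}$ or $\chi_{-4}$, according as $3\mid Nm$ or not. Let $\Gamma=\Gamma_0(N)$, and let $\nu$ be the character of $u^b$. Put
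\[
F_b=\frac{\theta^2u^b}{1+u},\qquad F_{1-b}=F_b|W=\frac{\theta^2u^{1-b}}{1+u},\qquad F_b+F_{1-b}=\sum c_nq^{n/m}.
\]
By \eqref{dim}, $F_b$ spans $S_4(\Gamma,\nu)$ and $F_{1-b}$ spans $S_4(\Gamma,\bar\nu)$.

The series $\sum(c_n/c_1)q^n$ lies in $S_4(\Gamma_0(Nm^2))$, and is identified by its coefficients up to the Sturm bound. For $(N,m)=(2,3)$ it is $\eta(3\tau)^8+4\eta(6\tau)^8$. In the other cases it is the newform
\[
q+3q^2+\cdots,\qquad q-4q^3+\cdots,\qquad q+3q^3+\cdots,\qquad q+8q^3+\cdots
\]
of level $27$, $8$, $12$ or $32$. Thus $c_n/c_1$ is always multiplicative, and $\sum\chi(n)(c_n/c_1)n^{-s}=L^*(f,s)$. Here $f$ is the form in the table, and the star removes the Euler factors at primes dividing $Nm$.

\begin{theorem}\label{thm:five}
In these five cases,
\[
\mathcal R(a,b)=\frac{3\pi^4\,L^*(f,4)}{N\sin^2(\pi b)\,L(\chi,3)^2}.
\]
\end{theorem}

For $Nm=4,8$ we have $L(\chi,3)=\pi^3/32$. For $Nm=9$ and $6$ the values are $4\pi^3/(81\sqrt3)$ and $\pi^3/(18\sqrt3)$. Also $L^*(f,4)=L(f,4)$ except at level $9$, where $L^*(f,4)=\frac{33}{32}L(f,4)$. So the theorem completes the proof of Eq.~\eqref{main}. We need two lemmas, in which $W$ is scaled to have determinant $1$.

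\begin{lemma}\label{dihedral}
There is a function $\ell$ as in Lemma \ref{closed}, with $G=\Gamma$, such that
\[
\partial\ell=\frac{u^b\,du}{u(1+u)},\qquad\partial\bar\ell=-\frac{u^{1-b}\,du}{u(1+u)}.
\]
If $C_2$ is the value at $s=2$ of $\sum c_nn^{-s}$, then
\[
(\eps_2\R\ell,F_b)=-\frac{9m^2\,C_2\,L^*(f,4)}{64N\sin(\pi b)\,L(\chi,3)^2}.
\]
\end{lemma}
\begin{proof}
Put $\xi=\sqrt N/(2\sin\pi b)$, which is at most $1$ in our five cases, and define
\[
\rho_0(T)=\begin{pmatrix}e^{\pi ib}&0\\0&e^{-\pi ib}\end{pmatrix},\qquad
\rho_0(W)=\begin{pmatrix}-i\xi&\sqrt{1-\xi^2}\\-\sqrt{1-\xi^2}&i\xi\end{pmatrix}.
\]
The traces of $\rho_0(W)$ and $\rho_0(TW)$ are $0$ and $\sqrt N$. So the relations $W^2=(TW)^{2N}=-1$ are preserved, and $\rho_0$ is a representation of $\Gamma_0(N)^+$ in $SU(2)$. Let $\nu^{1/2}$ be the character of $u^{b/2}$, and set
\[
\rho=\nu^{-1/2}\rho_0\ \text{ on }\Gamma,\qquad\sigma(\delta W)=\rho_0(W)^{-1}\rho(\delta)^{-1}.
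\]
Conjugation by $W$ inverts $\nu^{1/2}$, so \eqref{sigma} holds. Eq.~\eqref{dim} gives $3+3+2-8=0$, so Theorem \ref{thm:recip} applies.

Let $\ell=\frac12(U_W+V_W)$. The left side of \eqref{law} is then $2(\eps_2\R\ell,F_b)$. By Lemma \ref{UV}, $\ell$ is harmonic. It decays exponentially at both cusps, because $\nu$ is nontrivial there. The elliptic elements of $M$ with nonzero trace are the conjugates of $\pm(TW)^{\pm1}$, and $\Tr\sigma((TW)^{\pm1})=\sqrt Ne^{\pi ib}$. Since $1+u$ vanishes to order $N$ at $\tau_1$, we get
\[
\ell=-e^{\pi ib}\log|1+u|^2+O(1)
\]
there. A meromorphic differential with character $\nu^{\pm1}$ which decays at the cusps is determined by this residue. This proves the formulas for $\partial\ell$ and $\partial\bar\ell$.

Next we check that $\Gamma_0(Nm)$ acts on the first basis vector by $\chi(d)$. Put $T'=WTW^{-1}$, so that $\rho(T)^m=\rho(T')^m=1$.
\begin{itemize}
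\item For $(3,3)$ and $(2,4)$, $\rho$ is diagonal. On a matrix with bottom row $(Nc,d)$ we have $\rho_{11}=\chi(d)e^{-2\pi icd/m}$, as right multiplication by $T$ and $T'$ shows.
\item For $(2,2)$, the group $\Gamma_0(4)$ is generated by $-1$, $T$ and $T'^2$.
\item For $(3,2)$ and $(2,3)$ we have $\rho(TT')^3=1$ and $\rho(TT')^2=-1$ respectively. So $\chi_{-3}\rho$, respectively $\rho$, factors through $SL_2(\mathbb F_m)$, where $\Gamma_0(6)$ has image $\pm\langle T\rangle$.
\end{itemize}

Let $g\in M$ have bottom row $\sqrt N(d,e)$. If $d$ is prime to $m$, choose $d'$ with $dd'\equiv1\pmod m$. Then $g\in\Gamma_0(Nm)WT^{ed'}$, and \eqref{sigma} gives
\[
\sigma_{11}(g)=i\xi\,\chi(d)\,e^{-2\pi i\,ed'/m}.
\]
Otherwise $gTg^{-1}\in\Gamma_1(Nm)$, and \eqref{sigma} forces $\sigma_{11}(g)=0$. By Lipschitz's formula,
\[
(\R\mathbf b_\infty)_{11}=-\frac{8\pi^3\xi\,v^{3/2}}{N^{3/2}m^2L(\chi,3)}\sum_{n\equiv1\ (m)}w_nq^{n/m},\qquad w_n=\sum_{d\mid n}\chi(d)\frac{n^2}{d^2}.
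\]
Unfolding $\mathbf a_\infty$, we see that the cusp $\infty$ contributes
\[
-\frac{9\xi m^2}{16N^{3/2}L(\chi,3)}\sum_n\frac{c_n(F_b)\,w_n}{n^s}\bigg|_{s=4}
\]
to the last member of \eqref{law}, where $c_n(F_b)$ is the coefficient of $q^{n/m}$ in $F_b$.

Conjugation by $W$ moves the cusp $0$ to $\infty$. It replaces $\rho$ by $\nu^{1/2}\rho_0$ and the first basis vector by the second, so it replaces $\sigma_{11}$ by its complex conjugate. It also replaces $F_b$ by $F_{1-b}$ and $\eps$ by $-\eps$. The two changes of sign cancel, and the cusp $0$ contributes the same expression with $F_{1-b}$. Finally, Rankin's factorization shows that $\sum c_nw_nn^{-s}$ equals $C_2L^*(f,4)/L(\chi,3)$ at $s=4$.
\end{proof}

\begin{lemma}\label{norm}
Let $M_n=\int_0^\infty F_b(it/\sqrt N)t^ndt$. Then
\[
\|F_b\|^2=\frac{\sin^2(\pi b)\,M_1(M_0+M_2)}{2N^{5/2}} .
\]
\end{lemma}
\begin{proof}
Use the variable $z=\sqrt N\tau$. Let $p$ and $p'$ be the integrals of $e^{-\pi ib}F_b\cdot(1,z,z^2)\,dz$ from $\tau_1$ to $i\infty$ and from $\tau_1$ to $0$. Then
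\[
n:=p-p'=e^{-\pi ib}(iM_0,-M_1,-iM_2).
\]
Put $[n,p]=n_2\bar p_0-2n_1\bar p_1+n_0\bar p_2$. The triangle $(i\infty,0,\tau_1)$ and its mirror image form a fundamental domain. Apply Stokes' theorem with the primitive based at $i\infty$. The vertical sides cancel, and the other two leave $4N^2\|F_b\|^2=\Im[n,p]$.

On the line $\Re\tau=\frac12$ the function $e^{-\pi ib}F_b$ is real. Hence $\Re p$ is proportional to $(0,1,\sqrt N)$, and $[\Re p,\Im p]=0$. Applying $W$ shows likewise that $\Re p'$ is proportional to $(\sqrt N,1,0)$, and $[\Re p',\Im p']=0$. Therefore $\Im[n,p]=[\Re p+\Re p',\Im n]$. The first and last entries of $\Re n$ give
\[
\Re p+\Re p'=-\sin(\pi b)\left(M_0,\frac{M_0+M_2}{\sqrt N},M_2\right),
\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:five}]
Let $A_3(s)=(a)_s(\frac12)_s(1-a)_s/\Gamma(1+s)^3$, and put
\[
K(x)=\frac1{2\pi i}\int_{\Re s=-1/10}A_3(s)\frac{\pi^3\cos\pi s}{\sin^3\pi s}\,x^s\frac{ds}s .
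\]
Euler's beta integral gives $A(s)/A_3(s)=\frac{\sin\pi b}\pi\int_0^\infty x^s\frac{u^b\,du}{u(1+u)}$, and this is unchanged by $b\mapsto1-b$. So
\begin{equation}\label{conv}
\mathcal R(a,b)=\frac{\sin\pi b}{2\pi}\int_0^\infty K(x)\frac{(u^b+u^{1-b})\,du}{u(1+u)} .
\end{equation}

The function $xK'(x)$ solves the hypergeometric equation of $\theta$ and is holomorphic at $x=1$. It is therefore a combination of $\tau\theta$ and $P(\tau)\theta$, where $P=NX^2-1$. The residue at $s=0$ shows that it equals $2\pi^2\tau^2+O(1)$ as $\tau\to i\infty$. Hence $xK'=(2\pi^2/N)P\theta$, and \eqref{theta} gives $dK=(4\pi^3i/N)EP\,d\tau$.

On the imaginary axis, and on the arc from $\tau_0$ to $\tau_1$, we have $x>0$, so $K$ is real. Both $K$ and $\Phi_P$ vanish at $\tau_1$, where $x=\infty$. By \eqref{dPhi}, $K=-(4\pi^3/N)\Phi_P$ on these paths, and $(\partial-\bar\partial)\Phi_P$ vanishes along them. Thus \eqref{conv} becomes
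\[
\mathcal R(a,b)=\frac{2\pi^2\sin\pi b}N\int_0^{i\infty}\omega_P .
\]

Let $\lambda=(\eps_2\R\ell,F_b)/\|F_b\|^2$, which is real. Since $W$ interchanges $\partial\ell$ and $\partial\bar\ell$, Lemma \ref{closed} holds with $H=\lambda F_b$ and $H^*=-\lambda F_{1-b}$. The function $\phi_P$ vanishes at both cusps, because $\nu$ is nontrivial there. It follows that
\[
\int_0^{i\infty}\omega_P=-\frac{2\lambda(M_0+M_2)}{3\sqrt N}.
\]
By Lemma \ref{norm},
\[
\mathcal R(a,b)=-\frac{8\pi^2N}{3\sin(\pi b)M_1}\,(\eps_2\R\ell,F_b).
\]
Substituting $M_1=Nm^2C_2/(8\pi^2)$ and Lemma \ref{dihedral} completes the proof.
\end{proof}

\section{Conclusion}

Two problems remain. First, we have not proved \eqref{main} for the seven families of level at least $72$. For $b=\frac16$ the construction of Section \ref{others} gives $\xi>1$, so the representation is not unitary. A version of Theorem \ref{thm:recip} that allows cusp forms of weight $3$ might reach these cases.

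Second, Eq.~\eqref{real} is an integral over the positive real points of the torus. The Mahler measure of $\mathcal Q_1$ is an integral over the compact torus, which passes through nodes of the quintic, and we have not evaluated it. It would be interesting to know how it is related to the mixed periods of \cite{BGK}.

\end{document}
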